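\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Br}{\mathop{\rm Br}\nolimits}
\newcommand{\Bir}{\mathop{\rm Bir}\nolimits}
\newcommand{\Pic}{\mathop{\rm Pic}\nolimits}
\newcommand{\Am}{\mathop{\rm Am}\nolimits}
\newcommand{\e}{\varepsilon}
\begin{document}

\begin{center}
\Large\bf Canonical fibrations\\ of rationally connected fourfolds
\end{center}

\centerline{Claude. Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rationally connected complex fourfold $X$ has one of two properties. Either it carries a canonical fibration, which is compatible with all its Mori fiber space structures and is preserved by all its birational self-maps, or $X\times\PP^N$ is birational to a member of a bounded family. The number $N$ and the family do not depend on $X$. No assumption is made on singularities, on the type of the fibers or on general position. In particular, uniruled fourfolds with a primitive birational self-map are bounded up to stable birational equivalence. For threefolds one can take $N=0$.
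\end{abstract}

\noindent CONTENTS

\noindent Introduction

\noindent 1. Boundedness of Sarkisov links

\noindent 2. Fibrations into rational surfaces over a surface

\noindent 3. Construction of the canonical fibration

\noindent References

\section*{Introduction}

The rigidity theorems for Fano fiber spaces illustrate one principle: if a fibration is twisted enough, its base is a birational invariant of the total space. The method of maximal singularities confirms this for one class of fibers at a time. It requires fibers of well understood birational geometry and a numerical condition on a particular model.

In this paper a form of the principle is proved for all rationally connected varieties of dimension three and four at once. We show that only a bounded set of them, in the sense explained below, can fail to have an invariant base.

\subsection{Fibrations and bounded sets}

The ground field is $\CC$. Let $X$ be a rationally connected variety. A subfield $\CC\subset L\subsetneq\CC(X)$ is called a {\it fibration} if the geometric generic fiber of the corresponding rational map is irreducible and rationally connected. We write $\dim L$ for the transcendence degree of $L$, that is, the dimension of the base. A fibration is a {\it Mori structure} if $L=\CC(S)$ for a birational map of $X$ onto the total space of a Mori fiber space $V/S$ with terminal $\QQ$-factorial singularities.

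{\bf Definition 0.1.} A fibration $\Lambda\neq\CC$ is {\it canonical} if it is contained in every Mori structure of $X$ and is invariant under $\Bir X$.

Thus the base of every Mori fiber space birational to $X$ maps onto one and the same variety of positive dimension, and all birational self-maps of $X$ are fiber-wise over that variety.

A set of varieties, possibly equipped with morphisms, closed subsets or actions of finite groups, is {\it bounded} if its members occur as fibers of a single family over a scheme of finite type. It is {\it birationally bounded} if its members are birational to those of a bounded set. A set $\{X\}$ is {\it stably bounded} if $\{X\times\PP^N\}$ is birationally bounded for one fixed $N$.

\subsection{Statement of the results}

{\bf Theorem 1.} {\it There is a stably bounded set ${\cal E}$ such that every rationally connected fourfold $X\notin{\cal E}$ has a canonical fibration. These fibrations can be chosen so that their general fibers form a birationally bounded set.}

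{\bf Theorem 2.} {\it The rationally connected threefolds without a canonical fibration form a birationally bounded set.}

For pencils, the condition $X\notin{\cal E}$ takes the place of the usual conditions of twistedness.

{\bf Corollary 0.1.} {\it Let $V/\PP^1$ be any four-dimensional Mori fiber space with $V\notin{\cal E}$. For every birational map $V\dashrightarrow V'$ onto a Mori fiber space $V'/S'$ there is a rational map $S'\dashrightarrow\PP^1$ compatible with the two projections.}

A group of birational self-maps of a fourfold is {\it primitive} if it preserves no dominant rational map onto a variety of dimension 1, 2 or 3.

{\bf Corollary 0.2.} {\it The uniruled fourfolds $X$ with primitive group $\Bir X$, and in particular those with a primitive birational self-map, form a stably bounded set.}

{\bf Corollary 0.3.} {\it There is a constant $c$ such that a smooth projective rationally connected fourfold $X$ has a canonical fibration in each of the following cases:}

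(i) {\it the torsion subgroup of $H^3(X,{\mathbb Z})$ has order greater than $c$;}

(ii) {\it no variety stably birational to $X$ can be defined over a field of transcendence degree at most $c$ over $\QQ$.}

The construction of [1] gives conic bundles $Y$ over rational surfaces with arbitrarily large torsion in $H^3$, so that $X=Y\times\PP^1$ satisfies (i). In such examples the group $\Bir X$ is very large, and the Mori structure is far from unique.

The constants in our theorems are not effective. We do not know whether stabilization can be dropped in Theorem 1. We prove nothing in dimension five and higher, where one would need an analog of Proposition 2.3 for fibers of dimension at least three.

\subsection{Plan of the paper}

Any two Mori structures are joined by Sarkisov links. In \S 1 we check that every link is bounded along the general fiber over its own base. A link over a point therefore puts $X$ into a bounded set. The difficulty is that the number of links is not bounded, and their bases could drift without ever becoming a point.

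The key to excluding this is Proposition 2.3, proved in \S 2. Suppose that a fibration into rational surfaces over a surface has few degenerate fibers along each of two different pencils of rational curves, possibly on two different birational models. Then its total space is stably bounded.

In \S 3 we reduce conic bundles to this situation by applying the Sarkisov program a second time, to the base with a small multiple of the discriminant. This allows us to attach to each Mori structure a subfield which no link can change.

\subsection{Historical remarks}

The prototype of our theorems is the classification of surfaces over a non-closed field, where a conic bundle with at least eight singular fibers is canonical [12]. The invariance of the base was proved by Sarkisov [20] for conic bundles with a large discriminant, and by Pukhlikov [17] and Grinenko [9] for twisted pencils of del Pezzo surfaces of low degree. Pukhlikov extended it to many classes of fibrations with rigid fibers of higher dimension, see [18,19]. The question of what governs rigidity in general, raised in the introduction to [18], was our starting point. Birational unboundedness of twisted conic bundles was used by Lin [13]. For the role of rationally connected varieties in the study of primitive automorphisms see [23].

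We rely on the Sarkisov program of Hacon and McKernan [10] and on Birkar's boundedness theorem [3]. These were combined by Blanc, Lamy and Zimmermann [5] to construct quotients of Cremona groups; see also [16]. The closest work in method is the preprint [15] on special cubic fourfolds. It uses bounded marked diagrams and a second Sarkisov factorization on the threefold bases of conic bundles, and both devices appear below. There they serve to compute a numerical invariant of birational maps. The use of the unit equation for del Pezzo surfaces goes back to Scholl [21]. The birational meaning of the Brauer classes in Sec. 2.3 was studied by Auel and Bernardara [2].

\section{Boundedness of Sarkisov links}

In this section we put known results into the form that we need. A {\it contraction} is a surjective morphism with connected fibers between normal projective varieties. A pair is $\frac12$-lc if all its log discrepancies are at least $\frac12$. We use the minimal model program (MMP) of [4] freely.

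\subsection{Contractions of varieties of Fano type}

{\bf Lemma 1.1.} {\it Fix $\e>0$. Let $(G,B)$ run through the projective $\frac12$-lc pairs with $\dim G\leq4$, $B$ big and $K_G+B\sim_{\QQ}0$. The triples $(G,D,g)$, where $D$ is a reduced divisor with $\e D\leq B$ and $g\colon G\to H$ is a contraction, form a bounded set ${\cal P}(\e)$.}

{\bf Proof} (compare [11]). By [3, Corollary 1.2] the varieties $G$ form a bounded set. The degree of $D$ is at most $\e^{-1}\deg(-K_G)$, so the pairs $(G,D)$ are bounded too. It remains to bound $g$.

The anticanonical model of $G$ is a $\frac12$-lc Fano variety, so it also lies in a bounded set. Hence there is a fixed $m$ such that $|-mK_G|$ defines a birational map and $(G,\frac1mA)$ is klt for a general $A\in|-mK_G|$. By Noetherian induction it suffices to consider a family $({\cal G},{\cal A})$ over an irreducible base $T$ in which the pairs $(G,A)$ are dense. We may replace $T$ by any variety \'etale over it.

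We may then assume that $({\cal G},\frac1m{\cal A})$ is klt, that its log canonical class is trivial over $T$, and that ${\cal A}$ is big over $T$. So there is a boundary $\Gamma$ such that $({\cal G},\Gamma)$ and all its fibers are klt and $-(K_{\cal G}+\Gamma)$ is ample over $T$. Since $H^1({\cal O})=H^2({\cal O})=0$ on the fibers, we may assume that $\Pic{\cal G}\to\Pic G_t$ is surjective for all $t$.

By the cone theorem, the extremal rays of the fibers are spanned by curves of bounded degree. These form finitely many families, and we may assume that each family surjects onto $T$. Then a line bundle which is nef on one fiber is nef on all of them, and finitely many such line bundles support all faces of the cones of curves of all fibers. They are semiample over $T$. After shrinking $T$, the resulting morphisms restrict to all contractions of all fibers. Q.E.D. for the lemma.

\subsection{Chains of links}

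Let $Z$ be a smooth projective variety of dimension at most 4, let $\Delta$ be a reduced simple normal crossing divisor on $Z$, possibly zero, and let $\e\in(0,\frac12)$ be rational. Let $V/S$ be a Mori fiber space obtained by the $(K_Z+\e\Delta)$-MMP, and $\Delta_V$ the push-forward of $\Delta$. A contraction $S\to T$ is called {\it $\e$-bounded} if the general fiber over $T$ of the triple $(V,\Delta_V,V\to S)$ belongs to ${\cal P}(\e)$.

{\bf Proposition 1.1.} (i) {\it The identity $S\to S$ is $\e$-bounded.}

(ii) {\it Let $V/S$ and $V'/S'$ be two results of this MMP such that $Z\to V$ and $Z\to V'$ are morphisms. Then they are joined by a chain
$$
V/S=V_0/S_0,\quad V_1/S_1,\quad\dots,\quad V_k/S_k=V'/S'
$$
of results of the same MMP, with $\e$-bounded contractions $S_{i-1}\to T_i\leftarrow S_i$ that are compatible with the maps from $Z$.}

{\bf Proof.} (i) On the general fiber of $V/S$ the pair $(V,\e\Delta_V)$ is $\frac12$-lc and log Fano. Adding a general ample $\QQ$-divisor gives a boundary $B$ as in Lemma 1.1.

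(ii) The chain is constructed in [10, Theorems 1.3, 3.7 and Lemma 4.1]. As both maps are morphisms, $Z$ need not be blown up further. For each $i$ that construction gives a $\QQ$-divisor $\Theta$ with $\Theta-\e\Delta$ ample, such that $V_{i-1}$ and $V_i$ are weak log canonical models of $(Z,\Theta)$ and $T_i$ is its ample model.

Replace $\Theta-\e\Delta$ by a general $\QQ$-linearly equivalent divisor with small coefficients. Then $(Z,\Theta)$ is $\frac12$-lc, and so is $(V_j,\Theta_{V_j})$ for $j=i-1,i$. The class $K_{V_j}+\Theta_{V_j}$ is pulled back from $T_i$, and $\Theta_{V_j}\geq\e\Delta_{V_j}$ is big. Hence the general fiber over $T_i$ satisfies the assumptions of Lemma 1.1. Q.E.D. for the proposition.

\section{Fibrations into rational surfaces over a surface}

The aim of this section is Proposition 2.3. To prove it we attach to a geometrically rational surface a set of bad valuations which is controlled by each of its birational models. Then we show that this set in turn controls the total space.

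\subsection{Covers, units and Brauer classes}

{\bf Lemma 2.1.} {\it Let $U$ run through a bounded set of smooth irreducible quasi-projective varieties, and fix $m\geq1$.}

(i) {\it The finite \'etale covers of $U$ of degree at most $m$ are bounded.}

(ii) {\it The morphisms $U\to\PP^1\setminus\{0,1,\infty\}$ have graphs of bounded degree.}

(iii) {\it Every class in $\Br(U)[m]$ is represented, over a dense open subset, by a Severi--Brauer scheme from a bounded set. If $\dim U=m=2$, this scheme can be taken to be a conic bundle.}

{\bf Proof.} (ii) A general linear curve section of $U$ has bounded genus $g$ and a bounded number $b$ of punctures. By the Hurwitz formula a non-constant map from it to $\PP^1\setminus\{0,1,\infty\}$ has degree at most $2g-2+b$.

(i), (iii) Use Noetherian induction on the base $T$ of a family ${\cal U}\to T$. Over a dense open subset the family is topologically locally trivial. A fiber has finitely many covers of degree at most $m$ and finitely many classes in $H^2(U,\mu_m)$. After an \'etale base change they all extend to ${\cal U}$. This proves (i).

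The group $H^2(U,\mu_m)$ surjects onto $\Br(U)[m]$. For each of the finitely many classes choose a central simple algebra over the function field of the geometric generic fiber, and spread it out over an open subset that meets the general fiber. If $\dim U=m=2$, a quaternion algebra can be chosen, since period and index coincide on a surface [7]. Q.E.D. for the lemma.

{\bf Corollary 2.1.} {\it For $U$ as above, the conic bundles over $\CC(U)$ whose Brauer class is unramified along all prime divisors of $U$ have stably bounded total spaces. If $\dim U=2$, the total spaces are birationally bounded.}

{\bf Proof.} By purity the class lies in $\Br(U)[2]$. If a conic $Q$ and a Severi--Brauer variety $P$ have the same class, then $Q\times P$ is birational both to $Q\times\PP^{\dim P}$ and to $P\times\PP^1$. If $P$ is a conic, then $Q\cong P$. Q.E.D.

\subsection{Good reduction: the case $K^2\leq4$}

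Let $L\supset\CC$ be a field and $v$ a discrete valuation of $L$, trivial on $\CC$, with ring ${\cal O}_v$. A {\it Mori surface} $Y$ over $L$ is either a del Pezzo surface of Picard number one, or a relatively minimal conic bundle $Y\to C$ over a curve of genus zero. In the second case let $\alpha\in\Br L(C)$ be the class of the generic fiber and $\Sigma\subset C$ its ramification divisor, so that $\deg\Sigma=8-K_Y^2$. The {\it splitting field} of a geometrically rational surface is the Galois extension of $L$ whose group acts faithfully on the geometric Picard group.

{\bf Definition 2.1.} A del Pezzo surface is {\it good at} $v$ if it extends to a smooth family of del Pezzo surfaces over ${\cal O}_v$. A conic bundle is {\it good at} $v$ if $C$ extends to a smooth proper curve ${\cal C}$ over ${\cal O}_v$ such that the closure of $\Sigma$ is \'etale over ${\cal O}_v$ and $\alpha$ is unramified along the special fiber.

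{\bf Lemma 2.2.} {\it Let $Y$ be good at $v$. Then its splitting field is unramified at $v$. Moreover, $v$ extends to a discrete valuation of $L(Y)$ with ramification index one and regular residue field extension.}

{\bf Proof.} For a del Pezzo surface this is clear. For a conic bundle the splitting field is the Galois closure of the double covers of $\Sigma$ given by the residues of $\alpha$. On the regular two-dimensional scheme ${\cal C}$ the class $\alpha$ ramifies only along the closure of $\Sigma$, which is regular. By the reciprocity law for residues (see [1]), these double covers are unramified at its closed points. For the second claim, extend $v$ first by the special fiber of ${\cal C}$, and then by the special fiber of a smooth model of the conic. Q.E.D. for the lemma.

For $K_Y^2\leq4$ we describe good reduction in terms of moduli. Marked del Pezzo surfaces of degree $d\leq4$ have a fine moduli space ${\cal M}_d$, and the Weyl group acts on it and on the universal family. Taking four of the $9-d$ blown up points as the standard frame in $\PP^2$ makes ${\cal M}_d$ an open subset of $(\PP^1\setminus\{0,1,\infty\})^{2(5-d)}$. For pairs $(C,\Sigma)$ with $\deg\Sigma=r\geq4$ the same role is played by $M_{0,r}\subset(\PP^1\setminus\{0,1,\infty\})^{r-3}$ and the symmetric group.

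In both cases the object is obtained by Galois descent from a point $\lambda$ of the moduli space, defined over the field $L'$ of definition of the markings. A smooth model over ${\cal O}_v$ (with \'etale $\Sigma$) exists if and only if $L'$ is unramified at $v$ and $\lambda$ is an integral point of the moduli space at all places over $v$. Such a model is unique. In particular, goodness can be tested over the henselization of ${\cal O}_v$.

{\bf Proposition 2.1.} {\it Let $Y$ and $Y'$ be birational Mori surfaces with $K_Y^2\leq4$. Then $K_{Y'}^2\leq4$, and $Y$ is good at $v$ if and only if $Y'$ is.}

{\bf Proof.} By Iskovskikh's classification [12, Theorem 2.6], a birational map from $Y$ is a composition of links of the following kinds:

(a) elementary transformations of conic bundles;

(b) Geiser and Bertini links between del Pezzo surfaces, and the exchange of two conic bundles on a del Pezzo surface of degree 1 or 2;

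(c) the blow up of a rational point on a quartic del Pezzo surface, giving a conic bundle with $K^2=3$, and its inverse;

(d) the exchange of two conic bundles on a quartic del Pezzo surface.

They all preserve the inequality $K^2\leq4$. A link (a) does not change $(C,\alpha)$. The two ends of a link (b) are isomorphic, by the Geiser or Bertini involution.

For the other two kinds, let $Y_4\subset\PP^4$ be the quartic surface, $\Pi$ the pencil of quadrics through it, and $\Xi\subset\Pi$ the five singular quadrics. The conic through five general points of $\PP^2$ identifies ${\cal M}_4$ with $M_{0,5}$, and under this identification $Y_4$ corresponds to $(\Pi,\Xi)$, see [22]. Hence:

$(*)$ $Y_4$ is good at $v$ if and only if its splitting field is unramified at $v$ and $(\Pi,\Xi)$ has a smooth model with \'etale $\Xi$.

(c) Let $y$ be the blown up point. The conic bundle has $(C,\Sigma)=(\Pi,\Xi)$, and its fiber over a quadric is the conic of lines on that quadric through $y$. It has the same splitting field as $Y_4$. If the conic bundle is good, then $Y_4$ is good by Lemma 2.2 and $(*)$.

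Conversely, let $Y_4$ be good. Then $(\Pi,\Xi)$ has a smooth model, and the generic quadratic form is unimodular over the local ring of its special fiber. This form is isotropic, so it splits off a hyperbolic plane with unimodular complement. The complement defines our conic, so $\alpha$ is unramified along the special fiber.

(d) The two conic bundles $\pi_1,\pi_2$ are cut out by the two families of planes on a cone $Q_0\in\Xi(L)$. The surface $Y_4$ is a double cover of the base of this cone, branched over a curve of genus one. The four singular fibers of $\pi_1$ and the four points of $\Xi'=\Xi\setminus Q_0$ have the same $j$-invariant, namely that of this curve.

Assume that $\pi_1$ is good. Then the splitting field is unramified, and therefore $(\Pi,\Xi')$ has a smooth model with \'etale $\Xi'$. There are two cases.

If the closure of $Q_0$ in this model is disjoint from that of $\Xi'$, then $Y_4$ is good by $(*)$. The morphism $\pi_2$ extends to the smooth model, and on the special fiber it is again a conic bundle with four singular fibers. So $\pi_2$ is good.

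Otherwise the closure of $\Xi'$ has a rational point in the special fiber. It lifts to a quadric $Q_1\in\Xi'$ defined over the henselization. The reflection centered at the vertex of $Q_1$ is an automorphism of $Y_4$. In diagonal coordinates it changes the sign of one of the four variables that occur in $Q_0$, so it exchanges the two families of planes. Thus $\pi_1\cong\pi_2$ over the henselization, and $\pi_2$ is good again. Q.E.D. for the proposition.

\subsection{Good reduction: the case $K^2\geq5$}

Here the splitting field is not a birational invariant, and we keep only its essential part. Let $Y$ be a smooth projective geometrically rational surface over $L$ with $K_Y^2\geq5$. For any extension $k/L$, the surface $Y_k$ is rational as soon as it has a $k$-point [12].

A {\it presentation} of $Y$ is a list of at most five pairs $(E_j,\beta_j)$, where $E_j/L$ is a field extension of degree at most 3 and $\beta_j\in\Br(E_j)[6]$, such that for every extension $k/L$
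$$
Y(k)\neq\emptyset\quad\Longleftrightarrow\quad
\beta_j\ \mbox{vanishes over}\ E_j\otimes_Lk\ \mbox{for all}\ j.
$$
By the Lang--Nishimura lemma, birational surfaces have the same presentations.

There is always a presentation with all $E_j$ inside the splitting field of $Y$. Indeed, we may assume that $Y$ is minimal.

\begin{itemize}
\item For $K_Y^2=9$ take the class of the Severi--Brauer surface.
\item For $K_Y^2=8$ the surface is the Weil restriction of a conic over a quadratic \'etale algebra, or is birational to the product of a conic with $\PP^1$. Take the class of that conic.
\item For $K_Y^2=6$ there are an Azumaya algebra of degree 3 over a quadratic \'etale algebra and one of degree 2 over a cubic \'etale algebra, both of which split precisely when $Y$ has a point [6]. The two \'etale algebras are defined by the Galois action on the six lines.
\item For $K_Y^2=5$ a rational point always exists, and the list is empty.
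\end{itemize}

Given a presentation, let $P_j$ be any Severi--Brauer variety of class $\beta_j$, and put $W=\prod_jR_{E_j/L}P_j$. The varieties $Y$ and $W$ acquire points over the same fields and become rational over them. Considering $Y\times W$, we get a birational equivalence
\begin{equation}\label{stable}
Y\times\PP^{\dim W}\sim W\times\PP^2.
\end{equation}

Set $\Am(k)=\ker(\Br k\to\Br k(Y))$. By (\ref{stable}) this group can be computed on $W$. The Hochschild--Serre spectral sequence then shows that it is generated by the corestrictions to $k$ of the classes $\beta_j$ from the field factors of $E_j\otimes_Lk$, see [14]. In particular, it is killed by 6, and $\beta_j\in\Am(E_j)$.

Call a presentation {\it reduced} if no $\beta_j$ with $E_j\neq L$ is the restriction of a class $\gamma\in\Am(L)$. Reduced presentations exist. Indeed, such a pair $(E_j,\beta_j)$ can be replaced by $(L,\gamma)$: the class $\gamma$ vanishes over every field where $Y$ has a point, and its vanishing implies that of $\beta_j$.

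{\bf Proposition 2.2.} {\it Let $(E_j,\beta_j)$ be a reduced presentation of $Y$. Assume that some Mori surface $Y'$ birational to $Y$ is good at $v$. Then every $E_j$ is unramified at $v$, and every $\beta_j$ is unramified at all places over $v$.}

{\bf Proof.} By Proposition 2.1 we have $K_{Y'}^2\geq5$. Let $\Omega$ be the splitting field of $Y'$, which is unramified at $v$ by Lemma 2.2. Choose a presentation $(E_i',\beta_i')$ with $E_i'\subset\Omega$.

Suppose that $E_j$ does not embed in $\Omega$. Its degree is prime and $\Omega/L$ is Galois, so all the algebras $E_i'\otimes_LE_j$ are fields. Corestriction commutes with base change. Hence $\Am(E_j)$ is generated by the restrictions of the classes ${\rm cor}_{E_i'/L}\,\beta_i'\in\Am(L)$. Since $\beta_j\in\Am(E_j)$, the presentation is not reduced, a contradiction. So $E_j$ embeds in $\Omega$ and is unramified at $v$.

The class $\beta_j$ vanishes over $E_j(Y)$. By the second claim of Lemma 2.2, its residue at a place over $v$ vanishes in a regular extension of the residue field. Therefore the residue is zero. Q.E.D. for the proposition.

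\subsection{Bad valuations}

Now let $L$ be the function field of a complex surface and $Y$ a Mori surface over $L$. The {\it total space} of $Y$ is a fourfold with function field $L(Y)$. We define the {\it bad} divisorial valuations of $L$ as follows.

If $K_Y^2\leq4$, then $v$ is bad when $Y$ is not good at $v$. If $K_Y^2\geq5$, fix a reduced presentation; then $v$ is bad when some $E_j$ or some $\beta_j$ ramifies over $v$.

Every model of $L$ has only finitely many bad prime divisors. By Propositions 2.1 and 2.2,
\begin{equation}\label{bad}
\mbox{if some Mori surface birational to $Y$ is good at $v$, then $v$ is not bad.}
\end{equation}

{\bf Lemma 2.3.} {\it Fix an integer $n$ and a bounded set of smooth quasi-projective surfaces $U$. The Mori surfaces $Y$ over $\CC(U)$ with $K_Y^2\geq-n$ and with no bad prime divisors on $U$ have stably bounded total spaces.}

{\bf Proof.} Let $K_Y^2\geq5$. By purity, the normalization $U_j$ of $U$ in $E_j$ is \'etale over $U$, and $\beta_j\in\Br(U_j)[6]$. By Lemma 2.1 the covers $U_j$ are bounded and the $P_j$ can be chosen in a bounded set. So the total spaces of the varieties $W$ are birationally bounded, and we apply (\ref{stable}).

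Let $K_Y^2\leq4$, and let $U'$ be the normalization of $U$ in the field $L'$ of Sec. 2.2. It is an \'etale Galois cover, whose group $G$ lies in one of finitely many Weyl or symmetric groups. So $U'$ with its $G$-action is bounded. The coordinates of $\lambda$ avoid $0,1,\infty$ in codimension one, hence everywhere on $U'$. By Lemma 2.1 (ii), the graph of $\lambda$ has bounded degree.

If $Y$ is a del Pezzo surface, its total space is birational to the quotient by $G$ of the pull-back of the universal family under $\lambda$. It is therefore birationally bounded.

If $Y$ is a conic bundle, apply the same construction to the universal punctured curve $M_{0,r+1}\to M_{0,r}$. We get a smooth threefold over $U$, from a bounded set, with generic fiber $C\setminus\Sigma$. The class $\alpha$ is unramified along its horizontal prime divisors by the definition of $\Sigma$. It is unramified along the vertical ones by Definition 2.1 and the uniqueness of the smooth model. Now apply Corollary 2.1. Q.E.D. for the lemma.

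\subsection{Two pencils}

{\bf Definition 2.2.} Let $R\subset L$ be fibrations of a fourfold $X$ with $\dim R=1$ and $\dim L=2$. We call $R$ an {\it $n$-pencil of} $L$ if the generic fiber of $X$ over $L$ is birational to a Mori surface $Y$ with the following properties: $K_Y^2\geq-n$, and the places of $L/R$ at which $Y$ is not good have total degree at most $n$.

The surface $Y$ is allowed to depend on $R$.

{\bf Proposition 2.3.} {\it For fixed $n$, the fourfolds that have a fibration $L$ with two different $n$-pencils $R_1,R_2$ form a stably bounded set.}

{\bf Proof.} Define the bad valuations by means of the Mori surface belonging to $R_1$. Choose a smooth projective model $Z$ of $L$ on which both pencils are morphisms and the sum $\Delta$ of the bad prime divisors has simple normal crossings. Such a model is obtained by a log resolution, since any new bad divisor is exceptional.

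A general fiber $f_i$ of the $i$-th pencil is a rational curve, being the image of a rationally connected variety. By (\ref{bad}) we have $(\Delta\cdot f_i)\leq n$ for both $i=1$ and $i=2$. Put $\delta=1/(n+3)$. Then $((K_Z+\delta\Delta)\cdot f_i)<0$. So the $(K_Z+\delta\Delta)$-MMP over the base of the $i$-th pencil ends with a Mori fiber space whose base has function field $R_i$.

Join these two Mori fiber spaces by a chain as in Proposition 1.1. If all the $T_j$ were curves, all the bases would have the same function field, whereas $R_1\neq R_2$. So some $T_j$ is a point, and the pair $(V_j,\Delta_{V_j})$ lies in a bounded set depending only on $n$. Every prime divisor on $V_j$ comes from $Z$. Hence the complement $U$ of $\Delta_{V_j}$ in the smooth locus of $V_j$ has no bad prime divisors, and Lemma 2.3 applies. Q.E.D. for the proposition.

\section{Construction of the canonical fibration}

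Until Sec. 3.5, $X$ is a rationally connected fourfold. We choose a number $\e$, then a number $n$, then the set ${\cal E}$. None of them depends on $X$.

\subsection{Conic bundles}

We say that $L\to R$ is an {\it arrow of the first kind} if $L=\CC(S)$ and $R=\CC(T)$, where $V/S$ is obtained by the $K$-MMP from a smooth model of $X$ and $S\to T$ is $\frac13$-bounded (with $\Delta=0$).

Two terminal Mori fiber spaces birational to $X$ are results of the $K$-MMP on a common resolution. By Proposition 1.1, any two Mori structures are therefore joined by a chain of arrows of the first kind
\begin{equation}\label{chain}
L_0\to R_1\leftarrow L_1\to\dots\to R_k\leftarrow L_k,
\end{equation}
in which all the $L_i$ are Mori structures.

Let $M$ be a Mori structure of dimension 3, and $\alpha\in\Br M$ the class of its generic conic. A {\it log model} of $M$ is a smooth projective model $Z$ on which the reduced ramification divisor $\Delta_Z$ of $\alpha$ has simple normal crossings. Let $\e<\frac12$. An {\it $\e$-base} of $M$ is a field $L=\CC(S)$, where $V/S$ is a Mori fiber space obtained by the $(K_Z+\e\Delta_Z)$-MMP from some log model. If in addition $S\to T$ is $\e$-bounded and $R=\CC(T)$, we call $L\to R$ an {\it arrow of the second kind}. Both ends of an arrow are fibrations of $X$, by [8] and the rational connectedness of varieties of Fano type.

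{\bf Lemma 3.1.} {\it Any two $\e$-bases of $M$ are joined by a chain of the form {\rm(\ref{chain})}, consisting of arrows of the second kind.}

{\bf Proof.} Let $p\colon Z'\to Z$ be a birational morphism of log models. As $\e<\frac12$, the pair $(Z,\e\Delta_Z)$ is terminal. So
$$
K_{Z'}+\e\Delta_{Z'}-p^*(K_Z+\e\Delta_Z)
$$
is effective, and its support consists of all exceptional divisors. Hence the MMP of $Z'$ over $Z$ ends with $Z$.

Now take a log model that dominates the two given log models and the two Mori fiber spaces. Both fiber spaces are results of its MMP, and Proposition 1.1 applies. Q.E.D. for the lemma.

{\bf Lemma 3.2.} {\it There are a rational number $\e\in(0,\frac12)$ and an integer $n_0$ with the following property. Let $M\to R$ be an arrow of the first kind with $\dim M=3$ and $\dim R\in\{1,2\}$. Then $M$ has an $\e$-base $L$ such that either $L=R$, or $\dim L=2$ and $R$ is an $n_0$-pencil of $L$.}

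{\bf Proof.} Let $V\to S\to T$ define the arrow, and let $\eta$ be the generic point of $T$. Let $J\subset S_\eta$ be the union of the singular locus and the set over which $V_\eta\to S_\eta$ is not smooth. The class $\alpha$ ramifies only over $J$.

If $S_\eta$ is a curve, put $(Z_\eta,D)=(S_\eta,J)$. If it is a surface, take the minimal resolution on which the divisorial part of the preimage of $J$ has normal crossings, and then blow up the nodes of that divisor. Call the result $Z_\eta$, and let $D$ be the reduced divisorial part of the preimage of $J$. These operations are canonical, so they are defined over $R$. Extend $Z_\eta$ to a log model $Z\to T$ of $M$. Then $\Delta_Z|_{Z_\eta}\leq D$.

The general fibers of $V\to S$ over $T$ are bounded. Hence so are the corresponding pairs $(Z_t,D_t)$, in which $Z_t$ is a rational curve or a rational surface. By Noetherian induction there is a constant $b$ such that every $Z_t$ is covered by free rational curves $\ell$ with $(D_t\cdot\ell)\leq b$. Put $\e=1/(b+3)$. Then $K_Z+\e\Delta_Z$ is not pseudo-effective over $T$. Its MMP over $T$ gives an $\e$-base $L\supset R$.

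Assume that $L\neq R$. Then $\dim R=1$, $\dim L=2$, and $L$ defines a ruling $Z_t\to\PP^1$ whose fiber $f$ satisfies $(\Delta_Z\cdot f)<2/\e$. The generic fiber of $X$ over $L$ is birational to a relatively minimal conic bundle $Y$ with class $\alpha$, and $K_Y^2>8-2/\e$.

The surface $Y$ is good wherever the fiber of the ruling is smooth and transversal to $\Delta_Z$. We count the other fibers. The number of singular ones is bounded by the Picard number of $Z_t$. The number of those which contain a component or a node of $D_t$ is bounded, since $(Z_t,D_t)$ is bounded. By the Hurwitz formula, a horizontal component of $\Delta_Z|_{Z_t}$ of genus $g$ is tangent to at most $2g-2+4/\e$ fibers, and $g$ is bounded. This gives $n_0$. Q.E.D. for the lemma.

From now on $\e$ is fixed as in Lemma 3.2.

\subsection{The exceptional set}

{\bf Lemma 3.3.} (i) {\it The fourfolds that have an arrow $L\to\CC$ of either kind form a stably bounded set.}

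(ii) {\it There is an integer $n\geq n_0$ such that for every arrow $L\to R$ of either kind with $\dim L=2$ and $\dim R=1$, the field $R$ is an $n$-pencil of $L$.}

{\bf Proof.} Let $V\to S\to T$ define the arrow.

(i) For the first kind, $X$ is birational to the bounded variety $V$. For the second kind, the three-dimensional pair $(V,\Delta_V)$ is bounded and $X$ is birational to a conic bundle over $V$. The MMP extracts no divisors, so $\Delta_V$ is the whole ramification divisor of $\alpha$ on $V$. Apply Corollary 2.1 to the complement of $\Delta_V$ in the smooth locus of $V$.

(ii) The general fibers $V_t\to S_t\cong\PP^1$, together with $\Delta_{V}|_{V_t}$, are bounded. So outside a bounded number of points of $S_t$ this morphism is smooth, and for the second kind $\Delta_V|_{V_t}$ is also \'etale of bounded degree. For the first kind let $Y$ be the generic fiber of $V/S$, which is a del Pezzo surface of Picard number one. For the second kind let $Y$ be the relatively minimal conic bundle with class $\alpha$ over the generic fiber of $V/S$. In both cases $Y$ satisfies Definition 2.2 with a uniform $n$. Q.E.D. for the lemma.

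Fix this $n$. Let ${\cal E}$ be the union of the set in Lemma 3.3 (i) and the set in Proposition 2.3. It is stably bounded.

\subsection{The core of a fibration}

Assume that $X\notin{\cal E}$. Then no arrow ends at $\CC$. By Proposition 1.1 (i), the field $\CC$ is neither a Mori structure nor an $\e$-base. Also, a fibration of dimension 2 has at most one $n$-pencil. For a fibration $L$ of dimension 1 or 2 we can therefore define its {\it core}
$$
{\rm core}(L)=
\begin{cases}
R,&\mbox{if $\dim L=2$ and $R$ is an $n$-pencil of $L$,}\\
L,&\mbox{otherwise.}
\end{cases}
$$
For every arrow $L\to R$ with $\dim L\leq2$ we have
\begin{equation}\label{core}
{\rm core}(L)={\rm core}(R).
\end{equation}
Indeed, either $L=R$, or $R$ is an $n$-pencil of $L$ by Lemma 3.3 (ii).

Now let $M$ be a Mori structure of dimension 3. If it has no $\e$-base, put ${\rm core}(M)=M$. Otherwise put ${\rm core}(M)={\rm core}(L)$, where $L$ is an $\e$-base of $M$. By Lemma 3.1 and (\ref{core}), this does not depend on $L$.

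{\bf Proposition 3.1.} {\it All Mori structures of $X$ have the same core.}

{\bf Proof.} Consider one step $L\to R\leftarrow L'$ of the chain (\ref{chain}). If $\dim R=3$, then $L=R=L'$. Let $\dim R\in\{1,2\}$. By symmetry it suffices to show that ${\rm core}(L)={\rm core}(R)$. For $\dim L\leq2$ this is (\ref{core}). For $\dim L=3$, Lemma 3.2 gives an $\e$-base of $L$ which either equals $R$ or has $R$ as an $n$-pencil. In both cases its core is ${\rm core}(R)$. Q.E.D. for the proposition.

Mori structures exist by [4]. Let $\Lambda$ be their common core. It is a fibration of positive dimension, contained in every Mori structure.

The definition of the core uses only the field extension $L\subset\CC(X)$ and the constants $\e$ and $n$. Thus ${\rm core}(\chi^*L)=\chi^*{\rm core}(L)$ for every $\chi\in\Bir X$. Since $\chi^*$ permutes the Mori structures, $\chi^*\Lambda=\Lambda$. So $\Lambda$ is a canonical fibration.

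\subsection{The fibers of the canonical fibration}

If $\dim\Lambda\geq2$, the general fiber is a rational curve or surface. Let $\dim\Lambda=1$. By the definition of the core there are three possibilities.

If $\Lambda$ is a Mori structure, its general fiber is bounded by Proposition 1.1 (i).

If $\Lambda$ is an $\e$-base, the same proposition shows that its general fiber is birational to a conic bundle over a bounded surface, with Brauer class unramified outside a bounded curve. It is birationally bounded by Corollary 2.1.

Finally, let $\Lambda$ be an $n$-pencil. Its general fiber is birational to a threefold over $\PP^1$, whose generic fiber is a del Pezzo surface or a conic bundle with $K^2\geq-n$, having good reduction outside at most $n$ points. If $K^2\geq5$, this threefold is rational by Sec. 2.3 and Tsen's theorem. If $K^2\leq4$, repeat the proof of Lemma 2.3 with $U$ the complement of those points in $\PP^1$. That proof does not use minimality, and Corollary 2.1 is now applied to a surface. So the threefold is birationally bounded.

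Q.E.D. for Theorem 1.

\subsection{Threefolds and the corollaries}

{\bf Proof of Theorem 2.} Let $\dim X=3$. The conic bundles are now the Mori structures $M$ of dimension 2. Define log models, $\e$-bases and arrows as before. Lemma 3.1 is unchanged. The case of Lemma 3.2 in which $S_\eta$ is a curve gives an $\e$ such that, for every arrow $M\to R$ of the first kind with $\dim R=1$, the field $R$ is an $\e$-base of $M$.

By the second claim of Corollary 2.1, the threefolds with an arrow ending at $\CC$ are birationally bounded. For any other threefold, Lemma 3.1 shows that $M$ has at most one $\e$-base. Define ${\rm core}(M)$ to be this base if it exists, and $M$ otherwise. Let the core of a fibration of dimension 1 be the fibration itself. The arguments of Sec. 3.3 now apply without change. Q.E.D.

{\bf Proof of Corollary 0.1.} A canonical fibration of $V$ is contained in $\CC(\PP^1)$, has positive dimension and is algebraically closed in $\CC(V)$. So it equals $\CC(\PP^1)$, which is therefore contained in $\CC(S')$. Q.E.D.

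{\bf Proof of Corollary 0.2.} The maximal rationally connected fibration is invariant under $\Bir X$. So a uniruled fourfold with primitive $\Bir X$ is rationally connected. It has no canonical fibration, and hence lies in ${\cal E}$. Q.E.D.

{\bf Proof of Corollary 0.3.} For $X\in{\cal E}$, the variety $X\times\PP^N$ is birational to a fiber of one of finitely many smooth projective families. The torsion of $H^3$ is a stable birational invariant [1], and it is locally constant in these families. The families are defined over a finitely generated field, so their fibers are defined over fields of bounded transcendence degree. Hence for large $c$ each of the conditions (i), (ii) implies that $X\notin{\cal E}$. Q.E.D.

\section*{References}
{\small

\noindent 1. Artin M. and Mumford D., Some elementary examples of unirational varieties which are not rational. Proc. London Math. Soc. {\bf 25} (1972), 75--95.

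\noindent 2. Auel A. and Bernardara M., Semiorthogonal decompositions and birational geometry of del Pezzo surfaces over arbitrary fields. Proc. London Math. Soc. {\bf 117} (2018), 1--64.

\noindent 3. Birkar C., Singularities of linear systems and boundedness of Fano varieties. Ann. of Math. {\bf 193} (2021), 347--405.

\noindent 4. Birkar C., Cascini P., Hacon C. and McKernan J., Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

\noindent 5. Blanc J., Lamy S. and Zimmermann S., Quotients of higher-dimensional Cremona groups. Acta Math. {\bf 226} (2021), 211--318.

\noindent 6. Blunk M., Del Pezzo surfaces of degree 6 over an arbitrary field. J. Algebra {\bf 323} (2010), 42--58.

\noindent 7. de Jong A.J., The period-index problem for the Brauer group of an algebraic surface. Duke Math. J. {\bf 123} (2004), 71--94.

\noindent 8. Graber T., Harris J. and Starr J., Families of rationally connected varieties. J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

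\noindent 9. Grinenko M.M., Birational properties of pencils of del Pezzo surfaces of degrees 1 and 2. Sbornik: Mathematics {\bf 191} (2000), no. 5.

\noindent 10. Hacon C. and McKernan J., The Sarkisov program. J. Algebraic Geom. {\bf 22} (2013), 389--405.

\noindent 11. Hacon C. and Xu C., Boundedness of log Calabi--Yau pairs of Fano type. Math. Res. Lett. {\bf 22} (2015), 1699--1716.

\noindent 12. Iskovskikh V.A., Factorization of birational maps of rational surfaces from the viewpoint of Mori theory. Russian Math. Surveys {\bf 51} (1996), 585--652.

\noindent 13. Lin J., Birational unboundedness of $\QQ$-Fano threefolds. arXiv:math/0011242.

\noindent 14. Merkurjev A.S. and Tignol J.-P., The multipliers of similitudes and the Brauer group of homogeneous varieties. J. Reine Angew. Math. {\bf 461} (1995), 13--47.

\noindent 15. OpenAI, Irrational cubic fourfolds with geometric K3 categories. Preprint, September 2026, github.com/openai/math.

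\noindent 16. Prokhorov Yu. and Shokurov V., Tetragonal conic bundles. arXiv:2611.09365.

\noindent 17. Pukhlikov A.V., Birational automorphisms of three-dimensional algebraic varieties with a pencil of del Pezzo surfaces. Izvestiya: Mathematics {\bf 62} (1998), 115--155.

\noindent 18. Pukhlikov A.V., Birationally rigid varieties with a pencil of Fano double covers. II. Preprint, March 2004.

\noindent 19. Pukhlikov A.V., Birationally rigid Fano fibre spaces. II. arXiv:1407.0687.

\noindent 20. Sarkisov V.G., On conic bundle structures. Math. USSR Izv. {\bf 20} (1982), no. 2.

\noindent 21. Scholl A.J., A finiteness theorem for del Pezzo surfaces over algebraic number fields. J. London Math. Soc. {\bf 32} (1985), 31--40.

\noindent 22. Skorobogatov A.N., Del Pezzo surfaces of degree 4 and their relation to Kummer surfaces. Enseign. Math. {\bf 56} (2010), 73--85.

\noindent 23. Zhang D.-Q., Dynamics of automorphisms on projective complex manifolds. J. Differential Geom. {\bf 82} (2009), 691--722.
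}

\end{document}
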